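\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\al{\alpha}
\def\Om{\Omega}
\def\de{\delta}
\def\De{\Delta}
\def\lam{\lambda}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\si{\sigma}
\def\na{\nabla}
\def\pa{\partial}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cQ{\mathcal Q}
\def\oO{\overline\Om}
\DeclareMathOperator{\dv}{div}

\title{The Moser--Trudinger inequality with mean value zero and the global solutions of the Keller--Segel system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
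\footnotetext{2020 \emph{Mathematics Subject Classification}: 35B40, 35B44, 35K51, 46E35, 92C17.}
\footnotetext{\emph{Key words and phrases}: Moser--Trudinger inequality, Keller--Segel system, blow-up in infinite time, convergence to equilibrium, generic behavior.}

\begin{abstract}
We classify the global solutions of the fully parabolic Keller--Segel system with Neumann conditions on a bounded smooth planar domain, for every mass and without symmetry. A global solution either converges to a steady state, or its mass is a multiple of $4\pi$ and, in time average, all of it collapses into quantized Dirac masses. We then determine the typical behavior on every simply connected domain, in the absence of degradation. At the mass $4\pi$ given by the Moser--Trudinger inequality of Chang and Yang, typical solutions collapse onto the boundary in infinite time. Above this mass, typical solutions are not global. Here ``typical'' means that the initial datum lies outside a countable union of Lipschitz hypersurfaces. The main tool is a form of the Moser--Trudinger inequality which holds beyond the critical mass, with a logarithmic loss.
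\end{abstract}

\section{Introduction}
Let $\Om\subset\R^2$ be a bounded smooth domain, let $\cH=\{v\in H^1(\Om):\int_\Om v\,dx=0\}$, and let $\lam_1$ be the first positive Neumann eigenvalue of $-\De$. For $\al<\lam_1$ put $\|v\|_{1,\al}^2=\|\na v\|_2^2-\al\|v\|_2^2$. The Moser--Trudinger inequality on $\cH$ is
\begin{equation}\label{eq:MT}
\sup_{v\in\cH,\ \|v\|_{1,\al}\le1}\int_\Om e^{2\pi v^2}dx<\infty .
\end{equation}
Chang and Yang \cite{CY} proved it for $\al=0$, and Cianchi \cite{Ci} found the analogue in dimension $n$. The improvement to $0<\al<\lam_1$, with the existence of extremal functions, is due to Ng\^o and Nguyen \cite{NN} in the plane and to Nguyen \cite{Ng} in all dimensions. By Young's inequality, \eqref{eq:MT} implies that
\begin{equation}\label{eq:J}
J(v)=\frac12\|v\|_{1,\al}^2-m\ln\int_\Om e^v dx
\end{equation}
is bounded from below on $\cH$ when $0<m\le4\pi$.

One of the principal applications of \eqref{eq:MT} is to the system of Keller and Segel \cite{KS},
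\begin{equation}\label{eq:KS}
\begin{cases}
u_t=\dv(\na u-u\na v)&\text{in }\Om\times(0,T),\\
\tau v_t=\De v+\al v+u-\bar u&\text{in }\Om\times(0,T),\\
\pa_\nu u=\pa_\nu v=0&\text{on }\pa\Om\times(0,T).
\end{cases}
\end{equation}
Here $\tau>0$, $\al<\lam_1$, $u>0$ and $v(t)\in\cH$. The mass $m=\int_\Om u\,dx$ is conserved, $\bar u=m/|\Om|$, and $T\le\infty$ is the maximal existence time. Adding a function of time to $v$ removes the term $\bar u$, so $\al\le0$ gives the classical model with degradation rate $-\al$. The free energy and its dissipation are
\[
\cF=\int_\Om (u\ln u-uv)\,dx+\frac12\|v\|_{1,\al}^2,\qquad
\cD=-\frac{d\cF}{dt}=\int_\Om u|\na(\ln u-v)|^2dx+\tau\|v_t\|_2^2 .
\]
With $u_v=me^v/\int_\Om e^vdx$ we have
\begin{equation}\label{eq:FJ}
\cF=J(v)+m\ln m+\int_\Om u\ln\frac u{u_v}\,dx\ \ge\ J(v)+m\ln m,
\end{equation}
and the steady states are the pairs $(u_v,v)$ with $J'(v)=0$.

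Nanjundiah \cite{Na} and Childress and Percus \cite{CP} predicted that solutions aggregate into Dirac masses above a threshold mass. Using the inequality of Chang and Yang, Nagai, Senba and Yoshida \cite{NSY} and Gajewski and Zacharias \cite{GZ} showed that solutions with $m<4\pi$ are global and bounded. Bounded solutions converge, by a theorem of Feireisl, Lauren\c cot and Petzeltov\'a \cite{FLP}. For $m>4\pi$, $m\notin4\pi\N$, where $\N=\{1,2,\dots\}$, Horstmann and Wang \cite{HW} and Senba and Suzuki \cite{SS01} found unbounded solutions, but left open whether such solutions can be global. Blow-up in finite time has been obtained for radial solutions \cite{HV,Wi13} and for their restrictions to sectors \cite{FL}. Nagai, Senba and Suzuki \cite{NSS} described it when $\cF$ stays bounded.

Two basic questions remain: what can a global solution do, and what does a typical solution do? More is known in the parabolic--elliptic case $\tau=0$. There, collapse in infinite time was studied by Senba and Suzuki, see \cite{Su}. Recently Choi and Seo \cite{CS} proved that on a disc, for $\tau=0$ and $m\ge4\pi$, an open dense set of data leads to blow-up in finite or infinite time, with extensions to other domains and to surfaces. Their work is the closest to Theorems \ref{Main2} and \ref{Main3} below.

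In this paper we treat both questions for the fully parabolic system. For nonnegative measures of mass $m$ on $\oO$, weak convergence is metrized by
\[
d(\mu,\mu')=\sup\Big\{\int\phi\,d(\mu-\mu'):\phi\in C^1(\oO),\ \|\na\phi\|_\infty\le1\Big\}.
\]
Let $\cQ_m$ be the set of finite sums $\sum m_i\de_{x_i}$ of total mass $m$, where $m_i\in8\pi\N$ if $x_i\in\Om$ and $m_i\in4\pi\N$ if $x_i\in\pa\Om$. This set is compact, and it is empty unless $m\in4\pi\N$.

\begin{theorem}\label{Main1}
Let $\Om\subset\R^2$ be a bounded smooth domain, $\tau>0$ and $\al<\lam_1$. Every solution of \eqref{eq:KS} with $T=\infty$ satisfies exactly one of the following.
\begin{itemize}
\item[(i)] $(u(t),v(t))$ converges in $C^2(\oO)$ to a steady state as $t\to\infty$.
\item[(ii)] $m\in4\pi\N$, $\|u(t)\|_\infty\to\infty$, and $\displaystyle\frac1t\int_0^t d(u(s),\cQ_m)\,ds\to0$.
\end{itemize}
If (ii) holds and $\cF$ is bounded from below along the solution, then $d(u(t),\cQ_m)\to0$.
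\end{theorem}

Thus blow-up in infinite time is impossible when $m\notin4\pi\N$. In particular, none of the unbounded solutions of \cite{HW,SS01} with such a mass is global.

To discuss typical solutions, we take initial data with $u_0>0$ in the Banach space
\[
X=C(\oO)\times\big(W^{1,4}(\Om)\cap\cH\big),\qquad\text{and we put}\quad X_m=\Big\{(u_0,v_0)\in X:\int_\Om u_0\,dx=m\Big\}.
\]
A \emph{Lipschitz hypersurface} of a Banach space $E$ is a set $\{y+g(y)e:y\in E'\}$, where $E=E'\oplus\R e$, $E'$ is closed and $g:E'\to\R$ is Lipschitz. The same definition applies to $X_m$ after a translation. We call a set \emph{thin} if it is covered by countably many Lipschitz hypersurfaces. Thin sets are meagre, so their complements are dense.

\begin{theorem}\label{Main2}
Let $\Om\subset\R^2$ be a bounded, smooth, simply connected domain, $\tau>0$ and $\al=0$.
\begin{itemize}
\item[(a)] Every solution with $m=4\pi$ is global. For all data outside a thin subset of $X_{4\pi}$, we have $\|u(t)\|_\infty\to\infty$ and $d(u(t),4\pi\de_{p(t)})\to0$ as $t\to\infty$, for some points $p(t)\in\pa\Om$.
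\item[(b)] The data with $m>4\pi$ and $T=\infty$ form a thin subset of $X$. For each fixed $m>4\pi$ with $m\notin4\pi\N$, they form a thin subset of $X_m$.
\end{itemize}
\end{theorem}

The constant in \eqref{eq:MT} therefore separates three typical behaviors: convergence for $m<4\pi$, collapse in infinite time for $m=4\pi$, and blow-up in finite time for $m>4\pi$. We know of no earlier example of a global unbounded solution of \eqref{eq:KS}. The next result covers all domains and all degradation rates. Write $\al_-=\max\{-\al,0\}$.

\begin{theorem}\label{Main3}
For every bounded smooth domain $\Om\subset\R^2$, $\tau>0$ and $\al<\lam_1$, statement (b) of Theorem \ref{Main2} holds with the condition $m>4\pi$ replaced by $m\ge8\pi+\al_-|\Om|$.
\end{theorem}

The constant steady state is linearly stable in $X_m$ when $m<(\lam_1-\al)|\Om|$. So for $\al\le0$ this threshold is optimal up to an additive constant smaller than $8\pi$. We do not decide whether $p(t)$ converges, nor whether the time average in (ii) can always be removed when $m\ge8\pi$.

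The difficulty in Theorem \ref{Main1} is that \eqref{eq:MT} gives no lower bound for $\cF$ when $m>4\pi$. Our substitute, Proposition \ref{superMT}, is valid for every mass, and its loss is logarithmic in the size of the flux and in the Dirichlet energy. We control this loss by the dissipation and by negative powers of $u$. The decisive point is that $\ln\int_\Om u^{-p}dx$ grows at a rate of order $p^3\cD$ at most, up to a constant. For small $p$ this is too slow to offset the decrease of $\cF$. The remaining tools are classical: concentration analysis in the spirit of Brezis and Merle \cite{BM} and Li and Shafrir \cite{LS}, the symmetrized virial identity \cite{Su}, Moser's iteration of negative powers \cite{Mo}, and the convergence method of Simon \cite{Si}. The idea of bounding the energy of \eqref{eq:KS} by its dissipation comes from Winkler's work \cite{Wi13} on radial solutions.

Section 2 collects basic estimates. In Section 3 we study the concentration of densities with bounded dissipation. Section 4 contains the lower bounds for the free energy. Section 5 deals with steady states and with the data attracted by them. The three theorems are proved in Section 6.

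\section{Basic estimates for the solutions}
We use the standard local theory, which follows from the contraction principle and parabolic regularity. Each datum in $X$ with $u_0>0$ gives a unique maximal solution. It is smooth on $\oO\times(0,T)$, $u$ is positive, and $u$ is unbounded if $T<\infty$. The solution map $S_t$ is of class $C^1$ on an open subset of $X$, and its derivative is compact for $t>0$.

In Sections 2--4 we fix a solution. After a shift of time, we assume that it is smooth up to $t=0$. Constants may depend on this solution, but not on time. Let $w(t)\in\cH$ be defined by
\begin{equation}\label{eq:w}
-\De w=u-\bar u\ \text{ in }\Om,\qquad\pa_\nu w=0\ \text{ on }\pa\Om,
\end{equation}
and put
\[
h=v-w,\qquad\psi=\ln u-v,\qquad D=1+\cD .
\]
The bounds for the Neumann Green function give $\|w\|_2\le C$ and $w\ge-C$. From $u_t=\dv(u\na\psi)$ we get
\begin{equation}\label{eq:speed}
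d(u(s),u(t))\le\sqrt m\int_s^t\cD^{1/2}\qquad(s<t).
\end{equation}

\begin{lemma}\label{hbound}
We have $\|v\|_2\le C$, $\|h\|_{H^2}\le CD^{1/2}$ and $\|\na h\|_4\le CD^{1/4}$.
\end{lemma}
\begin{proof}
For $\phi$ of mean value zero, $j=0,1$ and $1\le p\le q\le\infty$, the Neumann heat semigroup satisfies (see \cite[Lemma 1.3]{Wi10})
\begin{equation}\label{eq:heat}
\|\na^je^{s\De}\phi\|_q\le C\big(1+s^{-\frac j2-\frac1p+\frac1q}\big)e^{-\lam_1s}\|\phi\|_p .
\end{equation}
Put $\phi(s)=u(s)-\bar u$ for $s\ge0$ and $\phi(s)=(-\De-\al)v(0)$ for $s<0$. Then $\|\phi(s)\|_1\le C$, and Duhamel's formula reads
\begin{equation}\label{eq:Duhamel}
v(t)=\int_0^\infty e^{\al\si}e^{\si\De}\phi(t-\tau\si)\,d\si,\qquad\text{while}\quad w(t)=\int_0^\infty e^{\si\De}\phi(t)\,d\si .
\end{equation}
Hence $\|v\|_2\le C$, and $\|\na e^{s\De}h\|_4\le Cs^{-1/4}$ for $0<s\le1$. Since $\De h=\tau v_t-\al v$, we have $\|h\|_{H^2}\le CD^{1/2}$. Finally $h=e^{s\De}h-\int_0^se^{\si\De}\De h\,d\si$, so that $\|\na h\|_4\le Cs^{-1/4}+Cs^{1/4}D^{1/2}$. Take $s=1/D$.
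\end{proof}

The next lemma is a regularity criterion of a familiar type, compare \cite{NSS}. Let $Q_r(x,t)=(\oO\cap\overline{B_r(x)})\times[t-r^2,t]$.

\begin{lemma}\label{parabolic}
There is $\ep_1>0$ with the following property. If $x_0\in\oO$, $0<R\le1$, $R^2\le t_0<T$ and $\int_{\Om\cap B_R(x_0)}u(t)\,dx\le\ep_1$ for all $t\in[t_0-R^2,t_0]$, then $u(x_0,t_0)\le4R^{-2}$.
\end{lemma}
\begin{proof}
Let $(x_1,t_1)$ maximize $\big(R-\max\{|x-x_0|,|t-t_0|^{1/2}\}\big)^2u(x,t)$ over $Q_R(x_0,t_0)$. Suppose that the maximum exceeds $4$, and put $r=u(x_1,t_1)^{-1/2}$. Then $Q_r(x_1,t_1)\subset Q_R(x_0,t_0)$, and $u\le4r^{-2}$ on $Q_r(x_1,t_1)$.

We claim that $|\na v|\le C/r$ on $Q_{r/2}(x_1,t_1)$. Let $c=\min\{1,1/(2\tau)\}$. By \eqref{eq:heat}, the part $\si\ge cr^2$ of \eqref{eq:Duhamel} contributes at most $C/r$. For $\si\le cr^2$, the gradient of the heat kernel is at most $C\si^{-3/2}e^{-|x-y|^2/(C\si)}$. Separating $y\in B_r(x_1)$ from $y\notin B_r(x_1)$, we bound this part by
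\[
C\int_0^{cr^2}\big(\si^{-1/2}r^{-2}+m\si^{-3/2}e^{-r^2/(C\si)}\big)d\si\le C/r .
\]
This proves the claim. The local maximum estimate for the first equation of \eqref{eq:KS}, with its no-flux condition, now gives
\[
r^{-2}=u(x_1,t_1)\le Cr^{-4}\iint_{Q_{r/2}(x_1,t_1)}u\,dx\,dt\le C\ep_1r^{-2},
\]
which is false for small $\ep_1$.
\end{proof}

If $u$ is bounded on $[t-1,t]$, then \eqref{eq:Duhamel} bounds $\na v$ on $[t-\frac12,t]$. H\"older and Schauder estimates then bound $(u,v)$ in $C^3(\oO)$ on $[t-\frac14,t]$, uniformly in $t$.

\begin{lemma}\label{negative}
Let $Y_p=\int_\Om u^{-p}dx$. There is a constant $C_1$, independent of $p\in(0,2]$, such that
\[
Y_p'+\|\na u^{-p/2}\|_2^2\le C_1\big(p^3D+p^{-1}\big)Y_p .
\]
\end{lemma}
\begin{proof}
With $\zeta=u^{-p/2}$, integration by parts gives
\[
Y_p'=-\frac{4(p+1)}p\|\na\zeta\|_2^2-(p+1)\int_\Om\na(\zeta^2)\cdot(\na w+\na h)\,dx .
\]
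By \eqref{eq:w}, $-\int_\Om\na(\zeta^2)\cdot\na w\,dx=\int_\Om\zeta^2(\bar u-u)\,dx\le\bar uY_p$. By Lemma \ref{hbound} and the inequalities of Gagliardo--Nirenberg and Young, the term containing $h$ is at most
\[
CD^{1/4}\|\na\zeta\|_2\big(\|\na\zeta\|_2^{1/2}\|\zeta\|_2^{1/2}+\|\zeta\|_2\big)\le\frac2p\|\na\zeta\|_2^2+C\big(p^3D+pD^{1/2}\big)Y_p .
\]
It remains to note that $pD^{1/2}\le p^3D+p^{-1}$.
\end{proof}

\section{Asymptotic behavior of almost stationary densities}
We first remove the boundary. Write $B_r=B_r(0)$. For $x_0\in\Om$, let $\Phi(y)=x_0+cy$ with $c>0$ so small that $\Phi(\overline{B_2})\subset\Om$. For $x_0\in\pa\Om$, let $\Phi$ be a conformal diffeomorphism from the closed upper half of $B_2$ onto a neighborhood of $x_0$ in $\oO$, which sends $0$ to $x_0$ and the diameter into $\pa\Om$. We call $\Phi$ a chart at $x_0$. Let $\tilde f=f\circ\Phi$ and $\omega=|\Phi'|^2$, both extended to $B_2$ by even reflection in the second case. Put $\rho=\omega\tilde u$ in $B_2$ and $\rho=0$ elsewhere. Then $\int\rho\le2m$, and masses at boundary points are doubled.

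Let $\Gamma(x)=-\frac1{2\pi}\ln|x|$ and $g=\tilde w-\Gamma*\rho$. We have $\De g=\bar u\omega$ in $B_2$ and $\|g\|_{L^1(B_2)}\le C$. Therefore
\begin{equation}\label{eq:chart}
\|g\|_{C^1(\overline{B_1})}\le C,\qquad \na\rho-\rho\na\Gamma*\rho=\rho\,\na\big(\ln\omega+g+\ln\tilde u-\tilde w\big)\quad\text{in }B_1,
\end{equation}
where $\ln\omega$ is Lipschitz. So far we have only used \eqref{eq:w}. For our solution $\ln u-w=h+\psi$, so that
\begin{equation}\label{eq:as}
\na\rho=\rho\,(\na\Gamma*\rho+\na H+\xi)
\end{equation}
in $B_1$, with $H=\ln\omega+g+\tilde h$ and $\xi=\na\tilde\psi$. By Lemma \ref{hbound},
\begin{equation}\label{eq:Hxi}
\int_{B_1}|\na H|^4dx\le CD,\qquad\int_{B_1}\rho|\xi|^2dx\le C\cD .
\end{equation}

In the rest of this section, a \emph{density} is a bounded, compactly supported function $\rho\ge0$ on $\R^2$ with $\int\rho\le2m$. It is understood to be Lipschitz where \eqref{eq:as} is imposed. The rescaling $\rho\mapsto r^2\rho(a+r\,\cdot)$ preserves \eqref{eq:as} and multiplies both integrals in \eqref{eq:Hxi} by $r^2$. Let $O$ be a disc or $\R^2$. A sequence of densities $\rho_k$, with associated $H_k,\xi_k$, is \emph{almost stationary in $O$} if on each disc $O'\Subset O$ equation \eqref{eq:as} holds for large $k$ and $\int_{O'}(|\na H_k|^4+\rho_k|\xi_k|^2)\,dx$ stays bounded.

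\begin{proposition}\label{quantization}
Let $\rho_k$ be almost stationary in $O$, and let $\rho_k\rightharpoonup\mu$ as measures in $O$. Then $\mu=\sum_{x\in\Sigma}a_x\de_x+f\,dx$ with $\Sigma$ finite and $a_x\in8\pi\N$, and $\rho_k\to f$ in $L^1_{\rm loc}(O\setminus\Sigma)$. If moreover $\rho_k|\xi_k|^2\to0$ in $L^1_{\rm loc}(O)$, then either $f=0$, or else $f>0$ a.e.\ and $\Sigma=\emptyset$.
\end{proposition}

Two lemmas are needed. Fix a smooth $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For a density which is Lipschitz in $B_{2r}(a)$, define
\begin{gather*}
\Theta_{a,r}(x)=\chi(|x-a|/r)(x-a),\qquad P(a,r)=-\int(\na\rho-\rho\na\Gamma*\rho)\cdot\Theta_{a,r}\,dx,\\
M(a,r)=\int_{B_r(a)}\rho\,dx,\qquad e(a,r)=\int_{|x-a|>r}\frac r{|x-a|}\,\rho\,dx,\qquad\Pi(s)=2s-\frac{s^2}{4\pi}.
\end{gather*}

\begin{lemma}\label{virial}
We have $|P(a,r)-\Pi(M(a,r))|\le Ce(a,r)$.
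\end{lemma}
\begin{proof}
Write $\Theta=\Theta_{a,r}$. Integration by parts and symmetrization give
\[
P(a,r)=\int\rho\dv\Theta\,dx-\frac1{4\pi}\iint\frac{(\Theta(x)-\Theta(y))\cdot(x-y)}{|x-y|^2}\rho(x)\rho(y)\,dx\,dy .
\]
In $B_r(a)$ we have $\dv\Theta=2$, and outside it $|\dv\Theta|\le Cr/|x-a|$. The kernel equals $1$ if $x,y\in B_r(a)$. Otherwise its modulus is at most $Cr/\max\{|x-a|,|y-a|\}$.
\end{proof}

\begin{lemma}\label{elliptic}
There is $\ep_0>0$ with the following property. If a density satisfies \eqref{eq:as} in $B_2$, with $\int_{B_2}(|\na H|^4+\rho|\xi|^2)\,dx\le1$ and $\int_{B_2}\rho\,dx\le\ep_0$, then $\|\rho\|_{L^2(B_1)}+\|\na\rho\|_{L^1(B_1)}\le C$.
\end{lemma}
\begin{proof}
Let $\eta(x)=\chi(|x|)$. Since $\eta(x)\le\eta(y)+C|x-y|$, the Hardy--Littlewood--Sobolev inequality gives $\int\eta^2\rho|\na\Gamma*\rho|\le C\|\eta\rho\|_{4/3}^2+C$. Also $\int\eta^2\rho|\na H|\le\|\eta\rho\|_{4/3}$ and $\int\eta^2\rho|\xi|\le C$. H\"older's inequality gives $\|\eta\rho\|_{4/3}^2\le\ep_0\|\eta^2\rho\|_2$. Hence, by Sobolev's inequality,
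\[
\|\eta^2\rho\|_2\le C\|\na(\eta^2\rho)\|_1\le C\ep_0\|\eta^2\rho\|_2+C,
\]
and the lemma follows for small $\ep_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{quantization}]
We pass to subsequences freely.

\emph{Step 1: the regular part.} Let $\Sigma$ be the finite set of points with $\mu(\{x\})\ge\ep_0$. By Lemma \ref{elliptic}, applied on small discs, $\rho_k$ is bounded in $W^{1,1}_{\rm loc}(O\setminus\Sigma)$ and in $L^2_{\rm loc}(O\setminus\Sigma)$. So $\mu$ has a density $f$ outside $\Sigma$, and $\rho_k\to f$ in $L^{4/3}_{\rm loc}(O\setminus\Sigma)$.

Assume that $\rho_k|\xi_k|^2\to0$ in $L^1_{\rm loc}(O)$. After subtracting constants, $H_k\rightharpoonup H$ in $W^{1,4}_{\rm loc}(O)$, and $\Gamma*\rho_k\rightharpoonup W$ both in $W^{1,3/2}_{\rm loc}(O)$ and in $H^2_{\rm loc}(O\setminus\Sigma)$, where $-\De W=\mu$. In the limit, $\na f=f\na(W+H)$ in the connected set $O\setminus\Sigma$. Thus $f=ce^{W+H}$ with $c\ge0$. Near an atom $x_0$ of mass at least $4\pi$ we have $W\ge-2\ln|x-x_0|-C$, because superharmonic functions are locally bounded from below. Since $H$ is continuous and $f$ is integrable, such an atom forces $c=0$.

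It remains to prove that the masses of the atoms lie in $8\pi\N$. We show this for all almost stationary sequences and all atoms of mass at most $j\ep_0/2$, by induction on $j$. The case $j=1$ is empty. Assume the statement for $j$, and let $0$ be an atom of mass $a\in[\ep_0,(j+1)\ep_0/2]$.

\emph{Step 2: rescaling.} Fix $B_{R_0}\Subset O$ with $\mu(\overline{B_{R_0}})<a+\ep_0/4$. Choose $r_k$ and $x_k$ so that
\[
\max_x\int_{B_{r_k}(x)\cap B_{R_0}}\rho_k\,dy=\int_{B_{r_k}(x_k)\cap B_{R_0}}\rho_k\,dy=a-\frac{\ep_0}2 .
\]
Then $r_k\to0$ and $x_k\to0$. The densities $\hat\rho_k=r_k^2\rho_k(x_k+r_k\,\cdot)$ are almost stationary in $\R^2$, and both of their error integrals tend to zero locally. Their limit $\hat\mu$ has total mass $\hat a\in[a-\ep_0/2,a]$. Its atoms have mass at most $a-\ep_0/2$, so the induction hypothesis applies to them. Let $P_k$ be the quantity $P$ for $\rho_k$. It is invariant under rescaling. Lemma \ref{virial} and dominated convergence give
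\begin{equation}\label{eq:twoends}
\lim_{R\to\infty}\limsup_{k\to\infty}|P_k(x_k,Rr_k)-\Pi(\hat a)|=0,\qquad
\lim_{\de\to0}\limsup_{k\to\infty}|P_k(x_k,\de)-\Pi(a)|=0 .
\end{equation}
If $\hat\mu$ has an atom, then it is purely atomic by Step 1, and $\hat a\in8\pi\N$. If it has none, then $\hat\rho_k$ is bounded in $L^2_{\rm loc}(\R^2)$, and \eqref{eq:as} shows that $P_k(x_k,Rr_k)\to0$ for each $R$. Then $\Pi(\hat a)=0$, that is, $\hat a=8\pi$. In both cases $\hat a\in8\pi\N$.

\emph{Step 3: the neck.} For large $k$, the mass of $\rho_k$ in $B_{R_0}\setminus B_{r_k}(x_k)$ is less than $\ep_0$. Let $R\ge4$, let $\de$ be small, and let $Rr_k\le s\le2\de$. Cover the annulus $A_s=\{s\le|x-x_k|\le2s\}$ by a bounded number of discs of radius $s/4$ centered in $A_s$. After rescaling, Lemma \ref{elliptic} gives $\|\rho_k\|_{L^{4/3}(A_s)}\le Cs^{-1/2}$. Hence
\[
\int_{A_s}|x-x_k|\,\rho_k\,(|\na H_k|+|\xi_k|)\,dx\le Cs^{1/2}.
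\]
Summing over dyadic values of $s$, we obtain $|P_k(x_k,\de)-P_k(x_k,Rr_k)|\le C\de^{1/2}$. By \eqref{eq:twoends}, $\Pi(a)=\Pi(\hat a)$. Since $a\ge\hat a\ge8\pi$ and $\Pi$ is strictly decreasing on $[4\pi,\infty)$, we conclude that $a=\hat a\in8\pi\N$.
\end{proof}

We apply the proposition in finitely many charts, using \eqref{eq:Hxi} and the connectedness of $\Om$.

\begin{corollary}\label{limits}
Suppose that $D(t_k)$ is bounded and $u(t_k)\rightharpoonup\mu$ on $\oO$. If $u(t_k)\to0$ in measure, then $\mu\in\cQ_m$. If $\cD(t_k)\to0$, then either $\mu\in\cQ_m$ or $\mu$ has no atoms.
\end{corollary}

\section{Free energy estimates}
We begin with the inequality which replaces \eqref{eq:MT} above the critical mass.

\begin{proposition}\label{superMT}
For every $m>0$ there is $C=C(\Om,m)$ with the following property. If $u\in C^1(\oO)$ is positive and has mass $m$, and $w\in\cH$ solves \eqref{eq:w}, then
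\[
\cE(u):=\int_\Om u\ln u\,dx-\frac12\|\na w\|_2^2\ \ge\ -C\ln\big(2+\|\na u-u\na w\|_1+\|\na w\|_2^2\big).
\]
\end{proposition}
\begin{proof}
Let $\Lambda=2+\|\na u-u\na w\|_1$. We work in a chart, with $|a|\le1/4$ and $r\le1/4$. By \eqref{eq:chart}, $|P(a,r)|\le C\Lambda r$. Lemma \ref{virial} gives $M(M-8\pi)\le Ce+C\Lambda r$, and hence $M-8\pi\le Ce+C\Lambda r$. The function
\[
N(r)=M(a,r)+e(a,r)=\int\min\Big\{1,\frac r{|x-a|}\Big\}\rho\,dx
\]
satisfies $rN'=e$. So there is $\gamma\in(0,1/2]$ such that $\gamma(N-8\pi)\le rN'+C\Lambda r$. Equivalently, $\big(r^{-\gamma}(N-8\pi)\big)'\ge-C\Lambda r^{-\gamma}$. Integrating from $r$ to $1/4$, we get
\begin{equation}\label{eq:Morrey}
M(a,r)\le8\pi+C\Lambda r^\gamma .
\end{equation}

Given $\ep\in(0,1]$, take $r=c(\ep/\Lambda)^{1/\gamma}\le1/8$, with $c$ so small that $M(a,2r)\le8\pi(1+\ep)$. Put $\theta=1/(2+4\ep)$. For $x\in B_r(a)$, \eqref{eq:chart} gives
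\[
\tilde w(x)\le\frac1{2\pi}\int_{B_{2r}(a)}\ln\frac1{|x-y|}\,\rho(y)\,dy+C\ln\frac1r .
\]
As in \cite{BM}, Jensen's inequality yields
\[
\int_{B_r(a)}e^{\theta\tilde w}dx\le r^{-C}\int_{B_1}|x|^{-\frac{2(1+\ep)}{1+2\ep}}dx\le\frac{Cr^{-C}}\ep .
\]
We sum over $Cr^{-2}$ discs in each of finitely many charts, and find $\int_\Om e^{\theta w}dx\le(\Lambda/\ep)^C$. Since $\int_\Om uw\,dx=\|\na w\|_2^2$, another application of Jensen's inequality gives
\[
\theta\|\na w\|_2^2-\int_\Om u\ln u\,dx\le m\ln\Big(\frac1m\int_\Om e^{\theta w}dx\Big)\le C\ln\frac\Lambda\ep .
\]
Finally $\frac12-\theta\le\ep$, and we choose $\ep=1/(1+\|\na w\|_2^2)$.
\end{proof}

We return to the solution, and we trade the Dirichlet energy for a norm of $1/u$.

\begin{lemma}\label{static}
Let $Z=1+\|u^{-1}\|_{H^1}$. There is a constant $C_0$ such that $\cF\ge-C_0\ln(2DZ)$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{eq:FE}
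\cF=\cE(u)+\frac12\|\na h\|_2^2-\frac\al2\|v\|_2^2\ge\cE(u)-C .
\end{equation}
Let $L=\|\na w\|_2^2$. We may assume that $L\ge1$ and $\int_\Om u\ln u\,dx\le L/2$, since otherwise $\cE(u)\ge-C$. We claim that
\begin{equation}\label{eq:L}
L\le C(DZ)^2 .
\end{equation}
To prove this, we split $\Om$ into three parts.

The inequality $ab\le a\ln a+e^b$ and \eqref{eq:MT} give $\frac{2\pi}L\int_\Om uw^2dx\le L/2+C$. So if $K$ is a large fixed multiple of $L$, then
\begin{equation}\label{eq:part1}
\int_{\{w\ge K\}}|\na w|^2dx=\int_\Om(u-\bar u)(w-K)_+dx\le\frac1K\int_\Om uw^2dx\le\frac L8 .
\end{equation}
Next let $\zeta=1/u$ and $\eta=(K-w)_+\le CL$. Testing \eqref{eq:w} with $\zeta^2\eta$ and using $u>0$, we get
\[
\int_{\{w<K\}}\zeta^2|\na w|^2dx\le4\int_\Om\eta^2|\na\zeta|^2dx+2\bar u\int_\Om\eta\zeta^2dx\le CL^2Z^2 .
\]
Hence, for $\ka=cL^{-1/2}Z^{-1}$ with a small fixed $c\in(0,1)$,
\begin{equation}\label{eq:part2}
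\int_{\{w<K,\ u\le\ka\}}|\na w|^2dx\le\frac L8 .
\end{equation}
On the set $\{u>\ka\}$ we write $\na w=\na\ln u-\na\psi-\na h$. This gives
\begin{align*}
\int_{\{u>\ka\}}|\na w|^2dx&\le\int_\Om(u-\bar u)\ln\max\{u,\ka\}\,dx+C\sqrt{LD/\ka}\\
&\le\frac L2+C+m\ln\frac1\ka+C\sqrt{LD/\ka}\ \le\ \frac L2+CL^{3/4}(DZ)^{1/2}.
\end{align*}
Adding \eqref{eq:part1} and \eqref{eq:part2}, we obtain \eqref{eq:L}.

Since $\|\na h\|_{H^1}\le CD^{1/2}$, \eqref{eq:MT} implies $\int_\Om\exp(D^{-1/2}|\na h|)\,dx\le C$. Using $ab\le a\ln a+e^b$ once more, we get $\int_\Om u|\na h|\,dx\le CLD^{1/2}$. Therefore
\[
\|\na u-u\na w\|_1\le\|u\na\psi\|_1+\|u\na h\|_1\le CLD^{1/2}.
\]
The lemma now follows from Proposition \ref{superMT}, \eqref{eq:FE} and \eqref{eq:L}.
\end{proof}

The constants $C_0$ and $C_1$ do not depend on $p$. We fix $p=2^{1-n}$, with $n\in\N$ so large that $C_0C_1p^2\le1/2$, and we define
\[
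\cG=\cF+\frac{C_0}p\ln(1+Y_p).
\]
From now on constants may depend on $p$. Lemma \ref{negative} gives
\begin{equation}\label{eq:G}
\cG'\le-\frac12D+C .
\end{equation}

\begin{proposition}\label{Gbound}
If $T=\infty$, then $\cG(t)\ge-C$ and $\int_0^tD\le C(1+t)$ for all $t\ge0$.
\end{proposition}
\begin{proof}
We first show that
\begin{equation}\label{eq:short}
\int_t^{t+\si}D\le1\quad\Longrightarrow\quad\cG(t)\ge-C\ln\frac2\si .
\end{equation}
Note that $\si\le1$. Let $s_0=t$, and let $q=2^ip$ with $0\le i\le n$. Given $s_i$, Lemma \ref{negative} bounds the integral of $\|u^{-q/2}\|_{H^1}^2$ over $[s_i,s_i+\si/(n+1)]$ by $CY_q(s_i)$. So this interval contains a time $s_{i+1}$ with
\[
\|u^{-q/2}(s_{i+1})\|_{H^1}^2\le\frac C\si Y_q(s_i),\qquad D(s_{i+1})\le\frac C\si .
\]
The embedding of $H^1$ into $L^4$ gives $Y_{2q}(s_{i+1})^{1/(2q)}\le(C/\si)^{1/q}Y_q(s_i)^{1/q}$. In the last step $q=2$, and we arrive at
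\[
Z(s_{n+1})\le C\si^{-2/p}(1+Y_p(t))^{1/p}.
\]
Since $\cF(t)\ge\cF(s_{n+1})$, Lemma \ref{static} proves \eqref{eq:short}.

Now fix $t$, and define $t_0=t<t_1<t_2<\cdots$ by $\int_{t_j}^{t_{j+1}}D=1$. As the solution is global, $t_j\to\infty$. If $t_j\le t+1$, then \eqref{eq:G} gives $\cG(t_j)\le\cG(t)-j/2+C$, and \eqref{eq:short} gives
\[
t_{j+1}-t_j\le Ce^{c(\cG(t)-j/2)}
\]
for some $c>0$. Summing over these $j$, we find $1\le Ce^{c\cG(t)}$. This is the first assertion. The second follows by integrating \eqref{eq:G}.
\end{proof}

To pass from $\cG$ to $\cF$, we need a bound for $Y_p$ which does not depend on the past. A diffuse part of the density provides one.

\begin{lemma}\label{positivity}
Let $T=\infty$, $A\ge1$ and $0<\ka\le1$. Suppose that $\int_t^{t+1}D\le A$ and that the set
\[
E=\big\{s\in[t,t+1]:|\{u(s)\ge\ka\}|\ge\ka\big\}
\]
has measure at least $\ka$. Then $\cF(t)\ge-C(A,\ka)$.
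\end{lemma}
\begin{proof}
Let $z=(\ln(\ka/u))_+$ and $\beta(s)=\int_\Om\big(z-(1-u/\ka)_+\big)dx\ge0$. The integrand is a $C^1$ function of $u$, with second derivative $u^{-2}\mathbf 1_{\{u<\ka\}}$. Hence, by \eqref{eq:w} and Lemma \ref{hbound},
\[
\beta'=-\|\na z\|_2^2-\int_\Om\na z\cdot(\na w+\na h)\,dx\le-\frac12\|\na z\|_2^2+\bar u\beta+C_2D .
\]
The function $V(s)=e^{-\bar u(s-t)}\beta(s)-C_2\int_t^sD$ therefore satisfies $V\ge-C_2A$ and $V'\le-c\|\na z\|_2^2$ on $[t,t+1]$. For $s\in E$, the function $z$ vanishes on a set of measure at least $\ka$, so $\|z\|_{H^1}\le C\|\na z\|_2$. Thus $V'\le-cV_+^2$ on $E$.

Let $s_1$ divide $E$ into two parts of equal measure. As $V$ is nonincreasing, integration gives $V(s_1)\le2/(c\ka)$. Consequently $\int_{s_1}^{t+1}\|\na z\|_2^2\,ds\le C$, and $\|z(s)\|_{H^1}\le C$ for some $s\in E$. By \eqref{eq:MT}, $Y_p(s)\le\ka^{-p}\int_\Om e^{pz}dx\le C$. Proposition \ref{Gbound} now gives $\cF(t)\ge\cF(s)\ge-C$.
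\end{proof}

\section{Steady states and their basins}
The first lemma is a local version of the theorem of \cite{FLP}.

\begin{lemma}\label{Simon}
If a global solution converges in $X$ to a steady state $(u_*,v_*)$ along a sequence $s_k\to\infty$, then it converges to $(u_*,v_*)$ in $C^2(\oO)$ as $t\to\infty$.
\end{lemma}
\begin{proof}
By \eqref{eq:MT}, $J$ is real analytic on $\cH$. Its Hessian at $v_*$ is a compact perturbation of an isomorphism. The \L ojasiewicz--Simon inequality \cite{Si,FM} therefore gives $\theta\in[1/2,1)$ such that $|J(v)-J(v_*)|^\theta\le C\|J'(v)\|_{\cH^*}$ for $v$ near $v_*$ in $\cH$.

Let $\mathcal B$ be a small ball in $X$ centered at $(u_*,v_*)$. In $\mathcal B$ we have $|\na(u/u_v)|^2\le Cu|\na\psi|^2$, so Poincar\'e's inequality gives $\|u-u_v\|_2^2\le C\cD$. The last integral in \eqref{eq:FJ} is at most $\int_\Om(u-u_v)^2/u_v\,dx$, and $J'(v)=u-u_v-\tau v_t$. Let $\cF_*$ be the energy of $(u_*,v_*)$, which is the limit of $\cF(t)$. We obtain $(\cF-\cF_*)^\theta\le C\cD^{1/2}$ whenever the solution lies in $\mathcal B$. Hence, as long as it stays in $\mathcal B$ after the time $s_k$,
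\[
d(u(t),u(s_k))+\|v(t)-v(s_k)\|_2\le C\int_{s_k}^t\cD^{1/2}\le C(\cF(s_k)-\cF_*)^{1-\theta}.
\]
Suppose that there is a first exit time $s_k'>s_k$ for every large $k$. By continuous dependence, $s_k'-s_k\to\infty$. By parabolic regularity, the exit points form a precompact set in $X$. The last estimate then shows that they converge to $(u_*,v_*)$, which is absurd. So the solution eventually stays in $\mathcal B$. As $\mathcal B$ is arbitrarily small, it converges in $X$, and hence in $C^2(\oO)$.
\end{proof}

We call a steady state $(u,v)$ \emph{unstable} if there is $\phi\in H^1(\Om)$, with mean value $\bar\phi$, such that
\begin{equation}\label{eq:unstable}
\int_\Om u\phi\,dx=0,\qquad\|\phi-\bar\phi\|_{1,\al}^2<\int_\Om u\phi^2dx .
\end{equation}

\begin{proposition}\label{instability}
Every steady state of mass $m$ is unstable in each of the following cases:
\begin{itemize}
\item[(1)] $m\ge8\pi+\al_-|\Om|$;
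\item[(2)] $\Om$ is simply connected, $\al=0$ and $m\ge4\pi$.
\end{itemize}
\end{proposition}

Case (1) is Hersch's argument \cite{He}. Case (2) is an eigenvalue bound of the type of Szeg\H o and Bandle \cite{Ba}; Bandle's theorem was applied to steady states in \cite{SS00}. To pass beyond the mass $4\pi$, we let the radial profile depend on the center, an idea used by Provenzano and Savo \cite{PS} for domains of the sphere.

\begin{proof}
(1) By Hersch's lemma, there is an injective conformal map $(\phi_1,\phi_2,\phi_3):\R^2\to S^2$ with $\int_\Om u\phi_i\,dx=0$ for $i=1,2,3$. The sum of the Dirichlet integrals over $\Om$ is twice the area of the image of $\Om$, and is thus less than $8\pi$. Also $\sum_i\|\phi_i-\bar\phi_i\|_2^2\le|\Om|$ and $\sum_i\int_\Om u\phi_i^2dx=m$. So some $\phi_i$ satisfies \eqref{eq:unstable}.

(2) Let $\Phi:B_1\to\Om$ be a Riemann map. For $a\in B_1$ put
\[
T_a(z)=\frac{z-a}{1-\bar az},\qquad\Phi_a=\Phi\circ T_a^{-1},\qquad\rho_a=|\Phi_a'|^2\,u\circ\Phi_a,\qquad M(r)=M_a(r)=\int_{B_r}\rho_a\,dx .
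\]
Since $-\De\ln u=u-\bar u$, we have $\De\ln\rho_a+\rho_a>0$. For such a density, Bol's inequality \cite{Ba} states that $\big(\int_{\pa B_r}\sqrt{\rho_a}\,ds\big)^2\ge\frac12M(8\pi-M)$. By the Cauchy--Schwarz inequality,
\[
b(r):=rM'-\frac{M(8\pi-M)}{4\pi}\ge0 .
\]
Taylor's formula gives $b(r)=\frac\pi4(\De\rho_a+\rho_a^2)(0)\,r^4+o(r^4)$, which is positive for small $r$. Define
\[
\phi_a(z)=z\exp\Big(\int_{|z|}^1\frac{M(s)}{4\pi s}\,ds\Big),\qquad F(r)=\phi_a(r),\qquad y=1-\frac M{4\pi}.
\]
Then $F(0)=0$, $F(1)=1$, $rF'=yF$, and $r(yF^2)'=\big(2y^2-\frac{rM'}{4\pi}\big)F^2$. It follows that
\begin{align*}
\int_{B_1}\big(|\na\phi_a|^2-\rho_a|\phi_a|^2\big)dx&=2\pi\int_0^1\Big(y^2+1-\frac{rM'}{2\pi}\Big)F^2\frac{dr}r\\
&=\frac{4\pi-m}2-\frac12\int_0^1bF^2\frac{dr}r<0 .
\end{align*}

It remains to choose $a$. The function $\Psi(a)=\int_{B_1}\rho_a\phi_a\,dx=\int_{B_1}\rho_0\,\phi_a\circ T_a\,dx$ is continuous in $B_1$. As $a\to a_0\in\pa B_1$, we have $T_a\to-a_0$ pointwise, and
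\[
\int_0^1\frac{M_a(s)}s\,ds=\int_{B_1}\rho_0\ln\frac1{|T_a|}\,dx\le C(1-|a|^2)\to0 .
\]
So $\Psi$ extends continuously to $\overline{B_1}$, with $\Psi(a)=-ma$ on $\pa B_1$. By Brouwer's theorem it has a zero $a\in B_1$. The real or the imaginary part of $\phi_a\circ\Phi_a^{-1}$ then satisfies \eqref{eq:unstable}.
\end{proof}

Condition \eqref{eq:unstable} says that the Hessian of $J$ has a negative direction. So on a simply connected domain, with $\al=0$ and $m=4\pi$, the infimum of \eqref{eq:J} is finite but not attained, although the supremum in \eqref{eq:MT} is attained.

\begin{proposition}\label{thin}
The data whose solutions converge to an unstable steady state form a thin subset of $X$. Those of mass $m$ form a thin subset of $X_m$.
\end{proposition}
\begin{proof}
Let $X_0\subset X$ be the subspace of pairs of mass zero. Let $\mathbb H$ be the space of pairs $(U,V)\in L^2(\Om)\times\cH$ with $\int_\Om U\,dx=0$, with squared norm $\|U\|_2^2+\|\na V\|_2^2$. The linearization of \eqref{eq:KS} is
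\begin{equation}\label{eq:lin}
U_t=\dv(\na U-U\na v-u\na V),\qquad\tau V_t=\De V+\al V+U .
\end{equation}

\emph{Step 1: a growing mode.} Let $(u,v)$ be an unstable steady state. The quadratic form
\[
\int_\Om\Big(\frac{U^2}u-2UV\Big)dx+\|V\|_{1,\al}^2
\]
is negative at $(u\phi,\phi-\bar\phi)\in\mathbb H$. We minimize it on $\mathbb H$ under the constraint $\int_\Om u|\na\vartheta|^2dx+\tau\|V\|_2^2=1$, where $-\dv(u\na\vartheta)=U$ and $\pa_\nu\vartheta=0$. The constraint is weakly continuous and the form is coercive on it. So the minimum $-\si<0$ is attained. The minimizer is smooth and satisfies
\[
\dv\big(u\na(U/u-V)\big)=\si U,\qquad\De V+\al V+U=\si\tau V,
\]
with Neumann conditions. Since $\na u=u\na v$, the pair $e^{\si t}(U,V)\in X_0$ solves \eqref{eq:lin}.

\emph{Step 2: $S_k'(x)X_0$ is dense in $X_0$ for every $k>0$ and every $x$ in the domain of $S_k$.} Let $A=\operatorname{diag}(-\De,-\De/\tau)$, a positive self-adjoint operator on $\mathbb H$. Along the solution starting at $x$, \eqref{eq:lin} has the form $y'+Ay=B(t)y$, where
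\[
\langle B(t)(U,V),(U_1,V_1)\rangle=\int_\Om(U\na v+u\na V)\cdot\na U_1\,dx-\frac1\tau\int_\Om(\al V+U)\De V_1\,dx .
\]
Since $\|\na v(t)\|_\infty\le Ct^{-1/4}$ on $(0,k]$, we have $|\langle B(t)y,z\rangle|\le Ct^{-1/4}\|y\|_{\mathbb H}\|A^{1/2}z\|_{\mathbb H}$. The coefficient is square integrable in time, so \eqref{eq:lin} defines bounded evolution operators $\mathcal U(s,s')$ on $\mathbb H$. The solutions of the adjoint equation satisfy
\[
\|z'-Az\|_{\mathbb H}\le Ct^{-1/4}\|A^{1/2}z\|_{\mathbb H}.
\]
By the backward uniqueness theorem for such inequalities with square integrable coefficient \cite[Chapter III, \S6]{Te}, an adjoint solution on $[0,s]$ which vanishes at $t=0$ vanishes identically. Thus $\mathcal U(s,0)$ has dense range, and $\mathcal U(s,0)X_0$ is dense in $\mathbb H$.

Suppose that $\ell\in X_0^*$ annihilates $S_k'(x)X_0=\mathcal U(k,0)X_0$. For $0<s<k$, the operator $\mathcal U(k,s)$ is bounded from $\mathbb H$ to $X_0$ by parabolic smoothing. Hence $\ell\circ\mathcal U(k,s)=0$. Letting $s\to k$, we get $\ell=0$.

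\emph{Step 3: an expanding cone.} Let $x_*$ be an unstable steady state. By Step 1, the compact operator $\mathcal L=S_1'(x_*)$ has the eigenvalue $e^\si>1$. Split $X=E_1\oplus E_2$, where $E_1$ corresponds to the spectrum outside the closed unit disc. There are numbers $1<b_2<b_1$ and an equivalent norm such that $\|\mathcal Ly\|\ge b_1\|y\|$ on $E_1$ and $\|\mathcal Ly\|\le b_2\|y\|$ on $E_2$. The cone
\[
\mathcal C=\{y_1+y_2:y_i\in E_i,\ \|y_1\|>\|y_2\|\}
\]
is open and symmetric, and it meets $X_0$ by Step 1.

Let $\mathcal B$ be a small open ball centered at $x_*$, so that $S_1-\mathcal L$ has a small Lipschitz constant in $\mathcal B$. If $x',x''\in\mathcal B$ and $x'-x''\in\mathcal C$, then $S_1(x')-S_1(x'')\in\mathcal C$, and the $E_1$ component of the difference grows by a fixed factor greater than $1$. Put
\[
W_k=\{x:S_j(x)\in\mathcal B\text{ for all integers }j\ge k\},\qquad k\in\N .
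\]
As $\mathcal B$ is bounded, $S_k(x')-S_k(x'')\notin\mathcal C$ for all $x',x''\in W_k$.

Fix $x\in W_k$. By Step 2 there is $e\in X_0$ with $S_k'(x)e\in\mathcal C$. Write $X=E'\oplus\R e$. If $x',x''$ are close to $x$ and $x'-x''=y+se$ with $y\in E'$ and $\|y\|<\ep|s|$, for a small $\ep>0$, then $s^{-1}(S_k(x')-S_k(x''))$ is close to $S_k'(x)e$ and lies in $\mathcal C$. So any two points of $W_k$ near $x$ satisfy $|s|\le\|y\|/\ep$. Since real Lipschitz functions extend from subsets, $W_k$ is contained near $x$ in a Lipschitz hypersurface. As $e\in X_0$, the same argument works inside $X_m$. By separability, $W_k$ is thin in $X$ and $W_k\cap X_m$ is thin in $X_m$.

Finally, countably many of the balls $\mathcal B$ cover the set of all unstable steady states. A datum whose solution converges to such a state belongs to one of the corresponding sets $W_k$.
\end{proof}

\section{Proof of main theorems}
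\begin{proof}[Proof of Theorem \ref{Main1}]
Put $\de(t)=\min\{1,d(u(t),\cQ_m)\}$, with $\de\equiv1$ if $\cQ_m$ is empty.

\emph{Case 1: $\cF(t)\to-\infty$.} We claim that $\frac1t\int_0^t\de\to0$. Otherwise there are $\ep\in(0,1)$ and arbitrarily large integers $N$ with $\int_0^N\de\ge4\ep N$. Then $\int_j^{j+1}\de\ge3\ep$ for at least $\ep N$ integers $j\in[0,N)$. By Proposition \ref{Gbound}, there is $A$ independent of $N$ such that $\int_j^{j+1}D>A$ for at most $\ep N/2$ of them. So infinitely many $j$ satisfy
\[
\int_j^{j+1}\de\ge3\ep\quad\text{and}\quad\int_j^{j+1}D\le A .
\]
For such $j$, the times $s\in[j,j+1]$ with $\de(s)\ge\ep$ and $D(s)\le A/\ep$ form a set of measure at least $\ep$. There is $\ka\in(0,\ep]$, independent of $j$, such that $|\{u(s)\ge\ka\}|\ge\ka$ at all these times. Indeed, otherwise $u$ would tend to zero in measure along a sequence of them, contrary to Corollary \ref{limits}. Lemma \ref{positivity} now gives $\cF(j)\ge-C(A,\ka)$ for infinitely many $j$. This contradiction proves the claim.

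\emph{Case 2: $\cF$ is bounded from below.} Then $\int_0^\infty\cD<\infty$. Suppose that $\de(t)$ does not tend to zero, and choose $t_k\to\infty$ with $u(t_k)\rightharpoonup\mu\notin\cQ_m$. By \eqref{eq:speed}, $d(u(t),\mu)\to0$ uniformly for $t\in[t_k-2,t_k]$. Choose $s_k\in[t_k-\frac14,t_k]$ with $\cD(s_k)\to0$. By Corollary \ref{limits}, $\mu$ has no atoms. So Lemma \ref{parabolic} applies with a fixed radius, and $u$ is bounded on $[t_k-1,t_k]$ uniformly in $k$. By the remark after that lemma, a subsequence of $(u(s_k),v(s_k))$ converges in $C^2(\oO)$. The limit is a steady state, because $\cD(s_k)\to0$. Lemma \ref{Simon} shows that (i) holds.

Now assume that (i) fails. In both cases $\frac1t\int_0^t\de\to0$, and in Case 2 even $\de(t)\to0$. In particular $\cQ_m\ne\emptyset$, so $m\in4\pi\N$. Since $d$ is bounded, the same limits hold for $d(u(t),\cQ_m)$. Suppose that $\|u(t_k)\|_\infty$ were bounded along some sequence $t_k\to\infty$. Then \eqref{eq:FE} would put us in Case 2, while $\de(t_k)$ would not tend to zero. This is impossible, so (ii) holds. The two alternatives clearly exclude each other.
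\end{proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
(a) We first check global existence; compare \cite{NSS}. Let $m=4\pi$ and suppose that $T<\infty$. By \eqref{eq:MT} and \eqref{eq:FJ}, $\cF$ is bounded from below, so $\int_0^TD<\infty$. By \eqref{eq:speed}, there is a measure $\mu$ with $d(u(t),\mu)=o(\sqrt{T-t})$ as $t\to T$. Since $u$ is unbounded, Lemma \ref{parabolic} shows that $\mu$ has an atom $x_0$.

Choose $t_k\to T$ with $(T-t_k)D(t_k)\to0$, and put $r_k=\sqrt{T-t_k}$. In a chart at $x_0$, the densities $r_k^2\rho(r_k\,\cdot,t_k)$ are almost stationary in $\R^2$. As $d(u(t_k),\mu)=o(r_k)$, they converge to $a\de_0$, where $a=\mu(\{x_0\})$ if $x_0\in\Om$ and $a=2\mu(\{x_0\})$ if $x_0\in\pa\Om$. Proposition \ref{quantization} gives $a\ge8\pi$, so $\mu=4\pi\de_{x_0}$. On the other hand, $Y_1$ is bounded on $[0,T)$ by Lemma \ref{negative}. So for a closed disc $K\subset\Om\setminus\{x_0\}$, the integral $\int_Ku\,dx\ge|K|^2/Y_1$ does not tend to zero. This is a contradiction, and $T=\infty$.

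By Propositions \ref{instability} and \ref{thin}, alternative (i) of Theorem \ref{Main1} holds only for a thin subset of $X_{4\pi}$. For all other data (ii) holds, and $\cF$ is bounded from below. Since $\cQ_{4\pi}=\{4\pi\de_p:p\in\pa\Om\}$, this proves (a).

(b) Let $m>4\pi$ with $m\notin4\pi\N$. By Theorem \ref{Main1}, a global solution of mass $m$ converges to a steady state. This state is unstable by Proposition \ref{instability}(2). By Proposition \ref{thin}, the data of all these solutions form a thin subset of $X$, and those of a fixed mass $m$ form a thin subset of $X_m$. The data with $m\in4\pi\N$ lie in countably many hyperplanes, whose union is thin in $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main3}]
The proof of Theorem \ref{Main2}(b) applies, with case (1) of Proposition \ref{instability} in place of case (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ba} C. Bandle, \emph{Isoperimetric inequalities and applications}, Pitman, Boston, 1980.

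\bibitem{BM} H. Brezis and F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991) 1223--1253.

\bibitem{CY} S.-Y. A. Chang and P. C. Yang, \emph{Conformal deformation of metrics on $S^2$}, J. Differential Geom. \textbf{27} (1988) 259--296.

\bibitem{CP} S. Childress and J. K. Percus, \emph{Nonlinear aspects of chemotaxis}, Math. Biosci. \textbf{56} (1981) 217--237.

\bibitem{CS} B. Choi and G. Seo, \emph{Generic singularity formation in two-dimensional Keller--Segel systems}, arXiv:2611.14237.

\bibitem{Ci} A. Cianchi, \emph{Moser--Trudinger inequalities without boundary conditions and isoperimetric problems}, Indiana Univ. Math. J. \textbf{54} (2005) 669--705.

\bibitem{FM} P. M. N. Feehan and M. Maridakis, \emph{\L ojasiewicz--Simon gradient inequalities for analytic and Morse--Bott functions on Banach spaces}, J. Reine Angew. Math. \textbf{765} (2020) 35--67.

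\bibitem{FLP} E. Feireisl, Ph. Lauren\c cot and H. Petzeltov\'a, \emph{On convergence to equilibria for the Keller--Segel chemotaxis model}, J. Differential Equations \textbf{236} (2007) 551--569.

\bibitem{FL} M. Fuest and J. Lankeit, \emph{Corners and collapse: Some simple observations concerning critical masses and boundary blow-up in the fully parabolic Keller--Segel system}, arXiv:2305.18839.

\bibitem{GZ} H. Gajewski and K. Zacharias, \emph{Global behaviour of a reaction-diffusion system modelling chemotaxis}, Math. Nachr. \textbf{195} (1998) 77--114.

\bibitem{HV} M. A. Herrero and J. J. L. Vel\'azquez, \emph{A blow-up mechanism for a chemotaxis model}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{24} (1997) 633--683.

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris S\'er. A \textbf{270} (1970) 1645--1648.

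\bibitem{HW} D. Horstmann and G. Wang, \emph{Blow-up in a chemotaxis model without symmetry assumptions}, European J. Appl. Math. \textbf{12} (2001) 159--177.

\bibitem{KS} E. F. Keller and L. A. Segel, \emph{Initiation of slime mold aggregation viewed as an instability}, J. Theoret. Biol. \textbf{26} (1970) 399--415.

\bibitem{LS} Y. Y. Li and I. Shafrir, \emph{Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two}, Indiana Univ. Math. J. \textbf{43} (1994) 1255--1270.

\bibitem{Mo} J. Moser, \emph{A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. \textbf{17} (1964) 101--134.

\bibitem{NSS} T. Nagai, T. Senba and T. Suzuki, \emph{Chemotactic collapse in a parabolic system of mathematical biology}, Hiroshima Math. J. \textbf{30} (2000) 463--497.

\bibitem{NSY} T. Nagai, T. Senba and K. Yoshida, \emph{Application of the Trudinger--Moser inequality to a parabolic system of chemotaxis}, Funkcial. Ekvac. \textbf{40} (1997) 411--433.

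\bibitem{Na} V. Nanjundiah, \emph{Chemotaxis, signal relaying and aggregation morphology}, J. Theoret. Biol. \textbf{42} (1973) 63--105.

\bibitem{NN} Q.-A. Ng\^o and V. H. Nguyen, \emph{An improved Moser--Trudinger inequality involving the first non-zero Neumann eigenvalue with mean value zero in $\mathbf R^2$}, arXiv:1702.08883.

\bibitem{Ng} V. H. Nguyen, \emph{Improved Moser--Trudinger inequality for functions with mean value zero in $\mathbb R^n$ and its extremal functions}, arXiv:1708.03028.

\bibitem{PS} L. Provenzano and A. Savo, \emph{The isoperimetric inequality for the first positive Neumann eigenvalue on the sphere}, preprint.

\bibitem{SS00} T. Senba and T. Suzuki, \emph{Some structures of the solution set for a stationary system of chemotaxis}, Adv. Math. Sci. Appl. \textbf{10} (2000) 191--224.

\bibitem{SS01} T. Senba and T. Suzuki, \emph{Parabolic system of chemotaxis: blowup in a finite and the infinite time}, Methods Appl. Anal. \textbf{8} (2001) 349--367.

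\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983) 525--571.

\bibitem{Su} T. Suzuki, \emph{Free energy and self-interacting particles}, Birkh\"auser, Boston, 2005.

\bibitem{Te} R. Temam, \emph{Infinite-dimensional dynamical systems in mechanics and physics}, second edition, Springer, New York, 1997.

\bibitem{Wi10} M. Winkler, \emph{Aggregation vs.\ global diffusive behavior in the higher-dimensional Keller--Segel model}, J. Differential Equations \textbf{248} (2010) 2889--2905.

\bibitem{Wi13} M. Winkler, \emph{Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller--Segel system}, J. Math. Pures Appl. \textbf{100} (2013) 748--767.
\end{thebibliography}

\end{document}
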